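\documentclass[reqno,a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\A}{\mathcal A}
\newcommand{\K}{\mathcal K}
\newcommand{\ex}{\mathbf e}
\newcommand{\g}{\gamma}
\newcommand{\ov}{\overline}
\newcommand{\mean}[1]{\langle #1\rangle}
\DeclareMathOperator{\diam}{diam}

\title[Typical polynomials of large degree]{On the Julia set and the core entropy of a typical polynomial of large degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Choose a monic centered polynomial of degree $d$ from the bifurcation measure, or equivalently choose its critical portrait uniformly in Thurston's space of primitive majors. We prove that, as $d\to\infty$, its Julia set, parametrized by external angles, converges in law to the conformal embedding of Aldous's Brownian tree. Jointly with this, the exponential of the core entropy, divided by $\sqrt d$, converges to the mean distance in that tree. The same holds for uniformly chosen postcritically finite polynomials with $d$-adic portraits. Every normalized plane continuum is approximated with a probability that stays bounded below as $d\to\infty$. The conformal estimates come from an eigenvector of Thurston's entropy algorithm.

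\vspace{0.1cm}
\noindent{\bf AMS(2020) Subject Classification}: 37F10, 37F20, 37B40, 60D05, 30C35.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}

W.~Thurston sought a global picture of the polynomials of degree $d$. He proposed to organize them by their critical portraits, which form the space ${\rm PM}(d)$ of \emph{primitive majors}, and to explore this space by means of the \emph{core entropy} \cite{Th}. For a postcritically finite polynomial $f$, the core entropy $h(f)$ is the topological entropy of $f$ on its Hubbard tree. It lies in $[0,\log d]$.

Gao \cite{G1} proved that $h(f)$ is computed from the critical portrait by a linear algorithm due to Thurston. Gao and Tiozzo \cite{GT} then showed that $h$ extends continuously to ${\rm PM}(d)$, the quadratic case being due to Tiozzo \cite{Ti} and to Dudko and Schleicher \cite{DS}. Later work treats the polynomials of entropy zero \cite{LP}, the maxima of $h$ \cite{Ke1}, its H\"older exponent on unicritical majors \cite{Ke2}, and its extension to all polynomials as $\log d$ times the dimension of the set of biaccessible angles \cite{G2}. On the geometric side, Lindsey \cite{Li} and Bishop and Pilgrim \cite{BP} built polynomials of large degree whose Julia sets approximate prescribed shapes.

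These results concern special parameters or local behaviour. They do not say what a polynomial of large degree usually looks like, nor where in $[0,\log d]$ its entropy usually lies. In this paper we answer both questions, and we find that one random object governs the two answers.

\subsection{An introduction to the results}

Let $\T=\R/\Z$ and $\tau(t)=dt$. A \emph{major} of degree $d$ will be a set of $d-1$ pairwise disjoint chords of the unit circle, the two ends of each chord having the same image under $\tau$. This image is the \emph{label} of the chord. The majors form the open dense stratum of ${\rm PM}(d)$, and the labels are local coordinates on it. We choose a random major $m$ in one of two ways.
\begin{itemize}
\item[(B)] The law of $m$ is the normalized Lebesgue measure.
\item[(P)] An integer $n=n(d)\ge3$ is given, and $m$ is uniform among the finitely many majors whose labels are distinct non-zero multiples of $d^{-n}$.
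\end{itemize}
In both cases $m$ is almost surely a critical portrait of a monic centered polynomial $f_m$ whose Julia set is a dendrite (Theorem \ref{realize}). In case (B) the law of $f_m$ is the \emph{bifurcation measure}, which for $d=2$ is the harmonic measure of the Mandelbrot set. In case (P) the polynomial is postcritically finite. We write $h(f_m)=h(m)$.

\begin{definition}[tree loop]
A \emph{tree loop} is a map $\g(t)=\psi(e^{2\pi it})$ from $\T$ to $\C$, where $\psi$ is continuous on $\{|z|\ge1\}$, maps $\{|z|>1\}$ conformally onto $\C\setminus\g(\T)$, and satisfies $\psi(z)=z+O(1/z)$.
\end{definition}

The landing points of the external rays of $f=f_m$ form a tree loop $\g_f$, whose image is the Julia set $J_f$.

A continuous function $e:[0,1]\to[0,\infty)$ with $e(0)=e(1)=0$ defines a pseudo-metric on $\T$,
\[\delta_e(s,t)=e(s)+e(t)-2\min_{[s,t]}e\qquad(0\le s\le t\le1),\]
which we call a \emph{tree metric}. A \emph{welding} of a tree metric $\delta$ is a tree loop $\g$ such that $\g(s)=\g(t)$ if and only if $\delta(s,t)=0$. If $\ex$ is the normalized Brownian excursion, then $\T$ with the tree metric $\delta_{2\ex}$ is the \emph{Brownian tree} of Aldous \cite{A}. For a function $\phi$ on $\T^2$ we write $\mean\phi=\iint\phi(s,t)\,ds\,dt$. Our main theorem is the following.

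\begin{theorem}\label{main}
Let $f_d$ be the random polynomial of degree $d$ given by {\rm(B)} or by {\rm(P)}. Almost surely $\delta_{2\ex}$ has a unique welding $\g_\infty$, and as $d\to\infty$,
\[\Bigl(\g_{f_d},\ \frac{\exp h(f_d)}{\sqrt d}\Bigr)\longrightarrow\bigl(\g_\infty,\ \mean{\delta_{2\ex}}\bigr)\]
in law, where loops carry the topology of uniform convergence.
\end{theorem}

In particular the Julia sets converge in law for the Hausdorff metric, together with their measures of maximal entropy. No rescaling of the plane is involved. The limit is a random dendrite homeomorphic to the Brownian tree. The variable $\mean{\delta_{2\ex}}$ is, up to a constant factor, the limit of the Wiener index of random trees, whose moments are known \cite{Ja}.

\begin{corollary}\label{cor}
In both cases $h(f_d)-\frac12\log d$ converges in law, and
\[\E\bigl[\exp h(f_d)\bigr]\sim\sqrt{\pi d/2}.\]
\end{corollary}

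Thus $h/\log d$, which takes all values in $[0,1]$, concentrates at $1/2$. The shape of the Julia set does not concentrate. Call a continuum $K\subset\C$ \emph{normalized} if it has logarithmic capacity $1$ and its equilibrium measure has barycenter $0$. Connected Julia sets of monic centered polynomials are normalized.

\begin{theorem}\label{support}
For every normalized continuum $K$ and all $w,\epsilon>0$,
\[\liminf_{d\to\infty}\ \mathbb P\Bigl({\rm dist}_H(J_{f_d},K)<\epsilon\ \text{ and }\ \Bigl|\frac{\exp h(f_d)}{\sqrt d}-w\Bigr|<\epsilon\Bigr)>0 .\]
\end{theorem}

So the polynomials that approximate a given shape, which exist by \cite{BP}, carry a definite part of the bifurcation measure in every large degree.

The limit $\g_\infty$ is not a new object. Lin and Rohde \cite{LR} welded the Brownian tree and obtained it as the limit of random true trees. Our proof gives its existence again without using their result, but it follows their principle of surrounding each point by chains of glued arcs at many scales; see also \cite{AJKS}. Brownian limits of laminations closely related to majors appear in \cite{FK}.

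The new difficulty is that a major prescribes only finitely many identifications. A finite set has capacity zero, so it gives no control of a conformal map. The remaining identifications are produced by the dynamics, and we reach them through Thurston's algorithm. We regard the algorithm as an operator on pseudo-metrics and show that, divided by $\sqrt d$, it tends to an operator of rank one. This gives the entropy. It also gives an eigenvector, analogous to the constant slope metric of Milnor and Thurston \cite{MT}, which is close to the Brownian metric in a H\"older norm. Its level sets supply enough ray pairs for a length--area argument.

The paper is organized as follows. Section \ref{basic} lists the known results that we use on random trees and conformal maps. Section \ref{majors} describes majors by their dual trees. In Section \ref{algorithm} we study Thurston's algorithm in large degree and compute the entropy. The theorems are proved in Section \ref{proof}.

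\section{Basic results about tree metrics and tree loops}\label{basic}

We write $|x-y|$ for the distance in $\T$, and $|X|$ for the Lebesgue measure of a set $X$. Two chords \emph{cross} if their four ends are distinct and alternate on the circle.

Let $\delta$ be a tree metric and $t\in\T$. The function $s\mapsto\delta(t,t+s)$ defines the tree metric $\delta(t+\cdot\,,t+\cdot)$; see \cite{LG,DL}. Two facts follow.
\begin{itemize}
\item[(T1)] If $u>0$ and the arc $(a,b)$ is a component of $\{\delta(t,\cdot)>u\}$, then $\delta(a,b)=0$.
\item[(T2)] If $\delta(a,b)=0$ and $\ov{ab}$ crosses $\ov{tx}$, then $\delta(t,x)=\delta(t,a)+\delta(a,x)$.
\end{itemize}
The sets $\{\delta(t,\cdot)=0\}$ are the \emph{classes} of $\delta$.

\begin{proposition}[see \cite{RY,LG,DL}]\label{brownian}
\begin{enumerate}
\item The excursion $\ex$ has the law of the norm of a three-dimensional Brownian bridge. In particular it is invariant under time reversal and is H\"older continuous with every exponent below $1/2$. On $[0,1/2]$ its law has density at most $2^{3/2}$ with respect to the three-dimensional Bessel process.
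\item For each fixed $t$, the process $s\mapsto\delta_{2\ex}(t,t+s)$ has the law of $2\ex$.
\item Almost surely every class of $\delta_{2\ex}$ has at most three points.
\end{enumerate}
\end{proposition}

Take a uniform tree on the vertex set $\{0,\ldots,d-1\}$, root it at $0$, and order the children of each vertex uniformly at random. The resulting plane tree is the Poisson Galton--Watson tree conditioned to have $d$ vertices. Its \emph{contour function} $C_d(k)$, $0\le k\le2d-2$, is the distance to the root after $k$ steps of the walk around the tree. We interpolate it linearly.

\begin{proposition}\label{contour}
\begin{enumerate}
\item {\rm\cite{A}} The functions $t\mapsto C_d((2d-2)t)/\sqrt d$ converge in law to $2\ex$.
\item {\rm\cite{JM}} Their H\"older constants for any fixed exponent below $1/2$ are tight.
\item {\rm\cite{ADJ}} Every moment of $\max C_d/\sqrt d$ is bounded independently of $d$.
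\end{enumerate}
\end{proposition}

\begin{proposition}\label{conformal}
Let $\psi(z)=z+O(1/z)$ be univalent on $\{|z|>1\}$ and continuous on $\{|z|\ge1\}$, and let $\g(t)=\psi(e^{2\pi it})$.
\begin{enumerate}
\item Suppose that $\g(a)=\g(b)$ with $a\neq b$. If $x\in[a,b]$, $x'\in[b,a]$ and $\g(x)=\g(x')$, then $\g(x)=\g(a)$.
\item {\rm(Beurling; see \cite[Chapter 9]{Po})} Every fiber of $\g$ has logarithmic capacity zero, hence Hausdorff dimension zero.
\item {\rm(Jones--Smirnov \cite{JS})} If $\g$ is H\"older continuous, then every homeomorphism of the sphere which is conformal off $\g(\T)$ is a M\"obius map.
\end{enumerate}
\end{proposition}

Item (1) holds because the rays of angles $a$ and $b$ close up to a Jordan curve in the sphere.

\section{Majors and their dual trees}\label{majors}

\subsection{The polynomial of a major}

A major cuts the disk into $d$ \emph{regions}. Each region meets the circle in arcs of total length $1/d$. The map $\tau$ sends these arcs onto $\T$, preserving the cyclic order and identifying only the two ends of each boundary chord \cite[Section 4]{G1}.

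A major is \emph{generic} if its labels are distinct and non-zero, and $\tau^k(\theta)\ne\theta'$ for all labels $\theta,\theta'$ and all $k\ge1$. Almost every major is generic.

\begin{theorem}[\cite{DF,Ki} for (B), \cite{BFH} for (P)]\label{realize}
To almost every major $m$, and to every major in {\rm(P)}, there corresponds a monic centered polynomial $f=f_m$ whose filled Julia set is a dendrite, such that the two rays of each chord of $m$ land at a common critical point. If $m$ is generic, and $\tau^k(x),\tau^k(y)$ lie in the closure of a common region for every $k\ge0$, then $\g_f(x)=\g_f(y)$. The map $m\mapsto f_m$ sends the Lebesgue measure to the bifurcation measure. In case {\rm(P)} the polynomial $f_m$ is postcritically finite.
\end{theorem}

\subsection{The dual tree of a random major}

The \emph{dual tree} of $m$ has a vertex for each region and an edge for each chord. An edge carries the label of its chord. If $0$ is not a label, we root the tree at the region containing the angle $0$, and the circle makes it a plane tree.

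\begin{lemma}\label{dual}
In case {\rm(B)} the dual tree is distributed as a uniform tree on $\{0,\ldots,d-1\}$, rooted at $0$, with independent uniform labels. As a plane tree it is the conditioned Poisson Galton--Watson tree.

The cases {\rm(B)} and {\rm(P)} can be coupled so that, with probability tending to $1$, both majors are generic, they have the same plane tree, and corresponding labels differ by at most $d^{-3}$.
\end{lemma}

\begin{proof}
A rooted tree with distinct non-zero labels comes from exactly one major. To construct it, take a copy of $\T$ for each vertex, rescaled to length $1/d$, and glue two adjacent copies at the point given by the label of their edge. Travel along these circles from the point $0$ of the root, changing circle at each gluing point. The tour has length $1$, and at time $t$ the position on the current circle is $\tau(t)$. The two visits to each gluing point are the ends of a chord.

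Number the chords. A rooted tree with edges numbered $1,\ldots,d-1$ is the same as a tree on $\{0,\ldots,d-1\}$ rooted at $0$. So, up to a null set, the space of numbered majors consists of one torus of labels for each such tree. This proves the first assertion.

The children of a vertex are ordered by the numbers $\theta'-\theta\in(0,1)$. Here $\theta'$ is the label of the edge to the child, and $\theta$ is the label of the edge to the parent, or $0$ at the root. These differences are independent and uniform, so the orders are independent and uniform.

Now round the labels down to multiples of $d^{-n}$. Since $\tau^n$ sends all of them to $0$, and $d^k-1$ is prime to $d$, the probability that they fail to be generic is $O(nd^{2-n})=O(1/d)$. Conditioned on being distinct and non-zero, they give the law (P), and rounding has then changed no order.
\end{proof}

\section{Thurston's entropy algorithm in large degree}\label{algorithm}

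\subsection{The algorithm as an operator}

Let $m$ be a major and $x,y\in\T$. Let $\theta_1,\ldots,\theta_p$ be the labels of the chords of $m$ that cross $\ov{xy}$, listed from $x$ to $y$. They are the labels along a path of the dual tree. Put $\theta_0=\tau(x)$ and $\theta_{p+1}=\tau(y)$. For a symmetric function $\phi$ on $\T^2$ define
\begin{equation}\label{operator}
D(x,y)=p,\qquad \A\phi(x,y)=\sum_{i=0}^p\phi(\theta_i,\theta_{i+1}).
\end{equation}

If the labels are rational, their forward orbits form a finite set $P$. Formula \eqref{operator}, with the terms $\phi(\theta,\theta)$ omitted, then defines a non-negative matrix acting on functions of pairs of distinct points of $P$. It is the transpose of the matrix in Thurston's algorithm. Let $\rho(m)$ be its spectral radius.

\begin{theorem}[\cite{G1,GT}]\label{gao}
There is a continuous function $h$ on ${\rm PM}(d)$ such that $h(m)=\log\rho(m)$ for rational $m$. If $m$ is a weak critical marking of a postcritically finite polynomial, as in case {\rm(P)}, then $h(m)$ is the core entropy of that polynomial.
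\end{theorem}

\subsection{Regular sequences of majors}

We isolate the properties of random majors that will be used. The degree $d$ may run through any sequence tending to infinity.

\begin{definition}[regular sequence]
Let $m_d$ be generic majors, with associated $D_d$ and $\A_d$, and let $\delta\not\equiv0$ be a tree metric. The sequence is \emph{regular with limit $\delta$} if the following hold.
\begin{itemize}
\item[(R1)] $D_d/\sqrt d\to\delta$ uniformly.
\item[(R2)] There is $B$ such that $D_d(x,y)+1\le B\sqrt d\,(|x-y|+1/d)^{1/3}$ for all $d,x,y$.
\item[(R3)] $\A_d\phi/\sqrt d\to\mean\phi\,\delta$ uniformly, for every continuous symmetric $\phi$.
\end{itemize}
\end{definition}

By (R1) the operators $\A_d/\sqrt d$ are uniformly bounded in the supremum norm. Hence it suffices to check (R3) on a dense set of $\phi$, and (R3) holds uniformly on compact sets of $\phi$.

\begin{proposition}\label{regular}
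In both cases {\rm(B)} and {\rm(P)}, every sequence of degrees has a subsequence along which the random majors can be realized on one probability space, together with $\ex$, so that almost surely they are eventually generic and regular with limit $\delta_{2\ex}$.
\end{proposition}

\begin{proof}
We show that the three properties hold in law or in probability. It is enough to consider angles that are not ends of chords.

Let $k(t)$ be the number of ends of chords in $[0,t]$. The region containing $t$ is the vertex reached by the contour after $k=k(t)$ steps. At that time $(k-C_d(k))/2$ regions have been traversed completely and $C_d(k)+1$ partly. Hence
\[|dt-k(t)/2|\le\max C_d+1 .\]
Since $D_d$ is the distance in the dual tree, Lemma \ref{dual} and Proposition \ref{contour}.(1) give (R1) in law.

Let $[x,y]\subset[0,1]$ have length $s$, and put $D=D_d(x,y)$. Each chord with both ends in $[x,y]$ cuts off a region of its own. So $[x,y]$ contains at most $2ds+D$ ends of chords. Proposition \ref{contour}.(2), with exponent $2/5$, gives
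\[D\le B_d\sqrt d\,(2s+D/d)^{2/5}\]
with tight constants $B_d$. If $D\le ds$, then $D\le2B_d\sqrt d\,s^{2/5}$. Otherwise $D\le 2B_d\,d^{1/10}D^{2/5}$, that is, $D\le(2B_d)^{5/3}d^{1/6}$. An arc containing $0$ is treated by cutting it at $0$. So (R2) holds with tight constants.

Fix $\phi$ and $\epsilon>0$. In case (B), condition on the dual tree without its plane structure. With probability tending to $1$ its diameter is at most $d^{3/4}$. Along a fixed path, the terms $\phi(\theta_i,\theta_{i+1})$, $1\le i<p$, with $i$ even are independent and have mean $\mean\phi$. The same holds for odd $i$. By Hoeffding's inequality, their sum differs from $(p-1)\mean\phi$ by more than $\epsilon\sqrt d$ with probability at most $4\exp(-cd^{1/4})$, where $c=c(\phi,\epsilon)>0$. There are at most $d^2$ paths, and the first and last terms of \eqref{operator} are bounded. Therefore
\[\sup|\A_d\phi-\mean\phi D_d|/\sqrt d\longrightarrow0\quad\text{in probability}.\]
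The same follows in case (P) from the coupling of Lemma \ref{dual} and the uniform continuity of $\phi$.

Pass to a subsequence along which the constants in (R2) converge in law jointly with the contour functions. Apply Skorokhod's representation theorem to these, to the indicator of genericity, and to the above errors for a countable dense set of $\phi$.
\end{proof}

\subsection{The entropy of a regular sequence}

\begin{proposition}\label{entropy}
If $m_d$ is regular with limit $\delta$, then $\exp h(m_d)/\sqrt d\to\mean\delta$.
\end{proposition}

\begin{proof}
Move the chords of $m_d$ very slightly so that the labels become rational. This changes $D_d$ by at most $2$ and preserves (R1) and (R3). By Theorem \ref{gao} it changes $h(m_d)$ as little as we wish. So we may assume that $m_d$ is rational, and estimate $\rho(m_d)$.

Put $W=\mean\delta$ and let $0<\epsilon<W$. For the positive function $\phi=\delta+\epsilon$, property (R3) gives, for large $d$,
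\[\A_d\phi\le\sqrt d\,\bigl((W+\epsilon)\delta+o(1)\bigr)\le\sqrt d\,(W+\epsilon)\,\phi .\]
Hence $\rho(m_d)\le\sqrt d\,(W+\epsilon)$.

Now take $\phi=\max(\delta-\epsilon,0)$, which vanishes on the diagonal and has $\mean\phi\ge W-\epsilon$. Where $\phi>0$ we have, for large $d$,
\[\A_d\phi\ge\sqrt d\,\bigl((W-\epsilon)\delta-o(1)\bigr)\ge\sqrt d\,(W-\epsilon)\,\phi ,\]
and elsewhere the resulting inequality is trivial. Moreover $\phi$ is positive at some pair of labels, since otherwise $\A_d\phi\le2\max\phi$, contrary to (R3). Hence $\rho(m_d)\ge\sqrt d\,(W-\epsilon)$.
\end{proof}

\section{The proof of Theorem \ref{main}}\label{proof}

It remains to prove that the loops converge. We use the following relation between a loop and a pseudo-metric.

\begin{definition}[compatible pair]
A tree loop $\g$ and a continuous pseudo-metric $\delta$ on $\T$ are \emph{compatible} if, for all $t\in\T$ and $u>0$, every component $(a,b)$ of $\{\delta(t,\cdot)>u\}$ satisfies $\g(a)=\g(b)$.
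\end{definition}

By (T1), a tree metric is compatible with its welding. The plan is as follows. We first construct pseudo-metrics compatible with the Julia sets and converging to the Brownian metric. We then show that a compatible pseudo-metric with many good scales controls the modulus of continuity of the loop. Finally we check that the Brownian metric has many good scales everywhere.

\subsection{The construction of an eigenvector $\delta_d$}

\begin{proposition}\label{eigen}
Let $m_d$ be regular with limit $\delta$. For large $d$ there are pseudo-metrics $\delta_d$ on $\T$ and numbers $\lambda_d>0$ such that
\[\A_d\delta_d=\lambda_d\delta_d,\qquad\delta_d\to\delta\text{ uniformly},\qquad\delta_d(x,y)\le H|x-y|^{1/4},\]
with $H$ independent of $d$.
\end{proposition}

\begin{proof}
Put $W=\mean\delta$, $S=\max\delta+1$ and $H=\max(B,4BS/W)$. Let $\K$ be the set of pseudo-metrics $\phi$ with
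\[\mean\phi=W,\qquad\phi\le S,\qquad\phi(x,y)\le H|x-y|^{1/4}.\]
It is compact and convex, and it contains $\delta$ by (R1) and (R2).

If $\phi$ is a pseudo-metric, so is $\A_d\phi$: it is the distance in the space obtained by gluing $d$ copies of $(\T,\phi)$ along the dual tree, as in the proof of Lemma \ref{dual}. For $\phi\in\K$ set
\[\lambda(\phi)=\mean{\A_d\phi}/W,\qquad\Phi(\phi)=\A_d\phi/\lambda(\phi).\]
By (R3) we have $\lambda(\phi)=\sqrt d\,(W+o(1))$ and $\Phi(\phi)=\delta+o(1)$, uniformly on $\K$. So for large $d$ we have $\lambda(\phi)\ge W\sqrt d/2$ and $\Phi(\phi)\le S$. Clearly $\mean{\Phi(\phi)}=W$.

Let $s=|x-y|$. If $s\ge1/d$, then (R2) gives
\[\A_d\phi(x,y)\le(D_d(x,y)+1)S\le2BS\sqrt d\,s^{1/4},\]
so $\Phi(\phi)(x,y)\le Hs^{1/4}$. Suppose that $s<1/d$. Each chord crossing $\ov{xy}$ has an end on the short arc from $x$ to $y$. So all the $\theta_i$ in \eqref{operator} lie in an arc of length $ds$, and
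\[\A_d\phi(x,y)\le 2Bd^{1/6}\cdot H(ds)^{1/4},\qquad\Phi(\phi)(x,y)\le\frac{4B}W\,d^{-1/12}\,Hs^{1/4}.\]
Thus for large $d$ the continuous map $\Phi$ sends $\K$ into itself. By Schauder's theorem it has a fixed point $\delta_d$.
\end{proof}

\subsection{The eigenvector is compatible with the Julia set}

\begin{proposition}\label{compatible}
Let $m$ be a generic major and let $f=f_m$ be as in Theorem \ref{realize}. If $\phi$ is a continuous pseudo-metric with $\A\phi=\lambda\phi$ and $\lambda>0$, then $\g_f$ and $\phi$ are compatible.
\end{proposition}

\begin{proof}
The chords of $m$ have \emph{generation} $1$. A chord has generation $k+1$ if it lies in a region and its image under $\tau$ has generation $k$. Since $m$ is generic, no end of such a chord is a label. So each of them has exactly one lift in each region.

We claim that for a chord $\ov{x'y'}$ of any generation,
\begin{equation}\label{additive}
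\phi(x',y')=0,\quad\text{and}\quad\phi(x,y)=\phi(x,x')+\phi(x',y)\ \text{ if $\ov{x'y'}$ crosses $\ov{xy}$}.
\end{equation}
For generation $1$ this is immediate from $\phi=\A\phi/\lambda$ and \eqref{operator}. Let $\ov{x'y'}$ have generation $k+1$ and lie in the region $V$. Then $\lambda\phi(x',y')=\phi(\tau x',\tau y')=0$. If it crosses $\ov{xy}$, then $\ov{xy}$ passes through $V$. Let $\phi(\theta_i,\theta_{i+1})$ be the corresponding term of $\A\phi(x,y)$. The sum $\A\phi(x,x')+\A\phi(x',y)$ is obtained by replacing this term with $\phi(\theta_i,\tau x')+\phi(\tau x',\theta_{i+1})$. As $\tau$ preserves the cyclic order on $V$, the image of $\ov{x'y'}$ crosses $\ov{\theta_i\theta_{i+1}}$. So the two sums agree by induction, and \eqref{additive} is proved.

Let $(a,b)$ be a component of $\{\phi(t,\cdot)>u\}$, so that $\phi(t,a)=\phi(t,b)=u$. Suppose that a chord $\ov{x'y'}$ of some generation crosses $\ov{ab}$, with $x'\in(a,b)$. Then $\phi(t,y')=\phi(t,x')>u$, so $y'\ne t$. Hence $\ov{x'y'}$ crosses $\ov{ta}$ or $\ov{tb}$, and \eqref{additive} gives $u\ge\phi(t,x')$, a contradiction.

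So no chord of any generation crosses $\ov{ab}$. In particular $a,b$ lie in the closure of a common region. By lifting to that region, we see that no chord of any generation crosses the image of $\ov{ab}$ either. By induction $\tau^k(a),\tau^k(b)$ lie in the closure of a common region for every $k$. Theorem \ref{realize} gives $\g_f(a)=\g_f(b)$.
\end{proof}

\subsection{The construction of surrounding curves}

Fix $M\ge1$ and $\kappa\in\{1,2\}$. The value $\kappa=2$ is the Brownian scaling, and $\kappa=1$ will be used for Theorem \ref{support}.

\begin{definition}[good scale]
Let $e\ge0$ be continuous on $\T$ or on an interval. A number $r=2^{-j}$ is a \emph{good scale} for $e$ if the truncation $\tilde e=\max(r,\min(e,4r))$ satisfies
\[|\{e\le4r\}|\le Mr^\kappa\quad\text{and}\quad|\tilde e(x)-\tilde e(y)|\le Mr\Bigl(\frac{|x-y|}{r^\kappa}\Bigr)^{1/5}\ \text{ for all }x,y.\]
It is \emph{very good} if the same bounds hold for the set $\{e\le8r\}$ and the truncation $\max(r/2,\min(e,8r))$.
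\end{definition}

\begin{proposition}\label{diameter}
Let $\g$ and $\delta$ be compatible, let $I\subset\T$ be an arc, and let $t\in I$. Suppose that $e=\delta(t,\cdot)$ has $N$ good scales $r$ with $\sup_Ie<r$ and $Mr^\kappa\le1/2$. Then
\[\diam\g(I)\le10\exp(-cN),\qquad c=c(M)>0 .\]
\end{proposition}

\begin{proof}
The letter $C$ denotes constants depending only on $M$. Let $\psi$ be the conformal map of $\g$, and put $\Psi(x,y)=\psi(e^{2\pi(y+ix)})$ on $\T\times[0,\infty)$. Let $z_0=\g(t)$ and $\eta=\diam\g(I)$. We have $\eta\le4$, and we may assume that $\eta>0$. We measure lengths in the metric
\[\varrho=\frac{|dz|}{|z-z_0|+\eta}.\]

\emph{The curves.} Let $r$ be one of the $N$ scales and let $u\in[r,2r]$. Call a component of $\{e>u\}$ \emph{big} if $e$ exceeds $4r$ on it. There is a big component, since $|\{e\le4r\}|<1$. Each big component contains an arc on which $e$ stays in $[2r,4r]$ and takes both extreme values. Such an arc has length at least $M^{-5}r^\kappa$. So there are at most $M^6$ big components.

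Their complement is a union of disjoint closed arcs $I_1,\ldots,I_k$, possibly degenerate. These lie in $\{e\le4r\}$, so $|I_j|\le Mr^\kappa$. One of them contains $I$. Consider the rectangles $I_j\times[0,|I_j|]$, and the images under $\Psi$ of their left, top and right sides. By compatibility these images join up to a closed curve $\Lambda_u$.

We claim that $\g(I)$ lies in the convex hull of $\Lambda_u$. Let $X$ be the image of the union of the rectangles, and $X'$ the image of the closure of its complement. These are closed sets, and $X\cup X'=\C$ because $\g$ is a tree loop. A point of $X\cap X'$ outside $\g(\T)$ lies on $\Lambda_u$. Any other point of $X\cap X'$ is $\g(x)=\g(x')$, with $x\in\bigcup I_j$ and $x'$ in the closure of a big component $(a,b)$. By Proposition \ref{conformal}.(1) it equals $\g(a)\in\Lambda_u$. So the boundary of the compact set $X\supset\g(I)$ is contained in $\Lambda_u$, and the claim follows.

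In particular $|z-z_0|+\eta\le2\diam\Lambda_u$ on $\Lambda_u$. The Euclidean length of $\Lambda_u$ is at least $2\diam\Lambda_u$. Therefore
\begin{equation}\label{long}
{\rm length}_\varrho(\Lambda_u)\ge1 .
\end{equation}

\emph{The area.} For a dyadic arc $Q\subset\T$ let $w(Q)$ be $|Q|$ times the supremum of $|\nabla\Psi|/(|\Psi-z_0|+\eta)$ on the box $Q\times[|Q|/2,|Q|]$. Since $\psi$ omits $z_0$, Koebe's theorems show that this function varies by a bounded factor on each box. The images of the boxes have disjoint interiors and lie in a fixed disk. Comparing with the $\varrho$-area of that disk, we get
\begin{equation}\label{area}
\sum_Qw(Q)^2\le C\log(10/\eta).
\end{equation}

\emph{The average length.} The curve $\Lambda_u$ uses the box of $Q$ only if $|Q|\le2Mr^\kappa$ and the tripled arc $3Q$ contains an end of a big component. Let $p_r(Q)$ be the probability of this condition when $u$ is uniform in $[r,2r]$. Averaging \eqref{long} over $u$ gives
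\begin{equation}\label{average}
1\le C\sum_Qw(Q)\,p_r(Q).
\end{equation}
There are at most $2M^6$ ends of big components, and $e=u$ at each of them. Thus $p_r(Q)$ is at most $1/r$ times the oscillation of $\tilde e$ on $3Q$, and
\[\sum_{|Q|=s}p_r(Q)\le C\ \text{ for each }s,\qquad p_r(Q)\le C\bigl(|Q|/r^\kappa\bigr)^{1/5}.\]
For two of our scales $r\le r'$, summing over dyadic $s\le2Mr^\kappa$ yields
\[\sum_Qp_r(Q)\,p_{r'}(Q)\le C\sum_s\bigl(s/r'^\kappa\bigr)^{1/5}\le C\,(r/r')^{\kappa/5}.\]
Hence $\sum_Q\bigl(\sum_rp_r(Q)\bigr)^2\le CN$. Now sum \eqref{average} over the $N$ scales, and apply the Cauchy--Schwarz inequality and \eqref{area}. We obtain $N^2\le CN\log(10/\eta)$, which is the desired bound.
\end{proof}

\subsection{The convergence of compatible loops}

\begin{definition}[tame tree metric]
A tree metric $\delta$ is \emph{tame} if its classes are finite and there are $M$ and $\kappa$ with the following property. For all large $n$ and every multiple $t$ of $8^{-n}$,
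\begin{enumerate}
\item at least $n/2$ of the scales $2^{-1},\ldots,2^{-n}$ are very good for $\delta(t,\cdot)$;
\item $\delta(t,\cdot)\le2^{-n-1}$ on the arc $[t,t+8^{-n}]$.
\end{enumerate}
\end{definition}

\begin{proposition}\label{stability}
Let $(\g_k,\delta_k)$ be compatible pairs. Suppose that $\delta_k$ converges uniformly to a tame tree metric $\delta$, and that $\delta_k(x,y)\le H|x-y|^{1/4}$ with $H$ independent of $k$. Then $\delta$ has a unique welding, and $\g_k$ converges to it uniformly.
\end{proposition}

\begin{proof}
Fix a large $n$ and a multiple $t$ of $8^{-n}$. The functions $\delta_k(t,\cdot)$ converge uniformly to $\delta(t,\cdot)$ and are bounded in the H\"older norm of exponent $1/4$. So they converge in the H\"older norm of exponent $1/5$. It follows that, for large $k$, each very good scale $r\ge2^{-n}$ of $\delta(t,\cdot)$ is a good scale of $\delta_k(t,\cdot)$, with $2M$ in place of $M$. Also $\delta_k(t,\cdot)<2^{-n}$ on $[t,t+8^{-n}]$. Discard the boundedly many scales with $2Mr^\kappa>1/2$. Proposition \ref{diameter} gives constants $C,c>0$ such that, for all large $n$,
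\[\limsup_{k\to\infty}\ \max_t\ \diam\g_k\bigl([t,t+8^{-n}]\bigr)\le C\exp(-cn).\]
Thus the loops $\g_k$, which are bounded by $2$, are equicontinuous, and every limit $\g$ is H\"older continuous. By the maximum principle and Hurwitz's theorem, $\g$ is the boundary function of a univalent map $\psi(z)=z+O(1/z)$.

We show that $\g$ is constant on each class of $\delta$. Let $(a,b)$ be an arc between two consecutive points of a class. Choose $t\notin[a,b]$ with $u=\delta(t,a)>0$. By (T2) we have $\delta(t,\cdot)>u$ on $(a,b)$. Given a compact arc $L\subset(a,b)$, choose $u'$ with $u<u'<\min_L\delta(t,\cdot)$. For large $k$, some component of $\{\delta_k(t,\cdot)>u'\}$ contains $L$ and is contained in $(a,b)$. Its ends have the same image under $\g_k$. Letting $k\to\infty$, and then letting $L$ exhaust $(a,b)$, we get $\g(a)=\g(b)$.

Conversely, suppose that $\g(s)=\g(t)$ and $\delta(s,t)>0$. For $0<u<\delta(s,t)$ let $(a_u,b_u)$ be the component of $\{\delta(s,\cdot)>u\}$ that contains $t$. By (T1) and the previous paragraph, $\g(a_u)=\g(b_u)$. By Proposition \ref{conformal}.(1), all the $a_u$ lie in the fiber of $\g(s)$. The H\"older continuous function $\delta(s,\cdot)$ maps the set of the $a_u$ onto an interval, so this set has positive Hausdorff dimension. This contradicts Proposition \ref{conformal}.(2).

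So the fibers of $\g$ are the classes of $\delta$. Then $\g(\T)$ is a dendrite and does not separate the plane. Hence $\g$ is a tree loop, and it is a welding of $\delta$.

If $\psi_1$ is the conformal map of any other welding, then $\psi_1\circ\psi^{-1}$ extends to a homeomorphism of the sphere which is conformal off $\g(\T)$. By Proposition \ref{conformal}.(3) and the normalization at infinity, it is the identity. Thus the welding is unique, and the whole sequence converges.
\end{proof}

\subsection{The Brownian metric is tame}

\begin{lemma}\label{bessel}
Let $R$ be twice a three-dimensional Bessel process on $[0,\infty)$, started at $0$, and let $\kappa=2$. There is $M$ such that, for every $n\ge1$, with probability at least $1-16^{-n}$, at least $3n/4$ of the scales $2^{-1},\ldots,2^{-n}$ are very good for $R$.
\end{lemma}

\begin{proof}
Let $T_0$ be the hitting time of $2^{-n-2}$. Put $a_i=R(T_i)$, and let $T_{i+1}$ be the first exit time from $(a_i/2,2a_i)$ after $T_i$. By the strong Markov property and scaling, the \emph{pieces}
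\[s\mapsto R(T_i+a_i^2s)/a_i,\qquad0\le s\le\sigma_i:=(T_{i+1}-T_i)/a_i^2,\]
are independent, with a common law that does not depend on $n$. Let $H_i$ be the H\"older constant of the $i$-th piece for the exponent $1/5$, and put
\[Y_i=1+\sigma_i+\log(1+H_i).\]
A piece is a Brownian motion with bounded drift, stopped when it leaves $(1/2,2)$. So $Y_i$ has a finite exponential moment. The same is true of $4^nT_0$, whose law does not depend on $n$. Since $1/R$ is a local martingale, $\log_2a_i$ is a simple random walk that steps up with probability $2/3$.

By Chernoff's bound there are constants $A,A'$ such that, with probability at least $1-16^{-n}$,
\[a_i>8\ \text{ for all }i\ge An,\qquad4^nT_0+\sum_{i<An}Y_i\le A'n .\]
Assume that this holds. For $r=2^{-1},\ldots,2^{-n}$ put
\[\xi(r)=\frac{T_0}{r^2}+\sum_{i:\ a_i\le16r}\Bigl(\frac{a_i}r\Bigr)^2Y_i .\]
Only indices $i<An$ occur here. Summing geometric series gives $\sum_r\xi(r)\le512A'n$. So at least $3n/4$ of the scales satisfy $\xi(r)\le\xi_0:=2048A'$.

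Let $r$ be such a scale. A piece that meets $\{R\le8r\}$ has $a_i\le16r$. Hence $|\{R\le8r\}|\le\xi_0r^2$. The truncation of $R$ to $[r/2,8r]$ can vary only during the pieces with $r/4\le a_i\le16r$. For these pieces $\sum Y_i\le16\xi_0$. So there are at most $16\xi_0$ of them, and each has $H_i\le\exp(16\xi_0)$. Adding their H\"older constants shows that $r$ is very good, with $M$ depending only on $\xi_0$.
\end{proof}

\begin{proposition}\label{tame}
Almost surely $\delta_{2\ex}$ is tame.
\end{proposition}

\begin{proof}
Fix $t$. By Proposition \ref{brownian}, each of the two processes $s\mapsto\delta_{2\ex}(t,t\pm s)$, $0\le s\le1/2$, has density at most $2^{3/2}$ with respect to the law of $R$. A scale which is very good for both is very good for $\delta_{2\ex}(t,\cdot)$, with $2M$ in place of $M$. By Lemma \ref{bessel}, condition (1) fails at $t$ with probability at most $6\cdot16^{-n}$. There are $8^n$ values of $t$, so (1) holds for all large $n$ by the Borel--Cantelli lemma.

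Condition (2) holds because $\ex$ is H\"older continuous with exponent $2/5$ and $8^{2/5}>2$. The classes are finite by Proposition \ref{brownian}.(3).
\end{proof}

\subsection{The end of the proofs}

\begin{proof}[\bf Proof of Theorem \ref{main}]
Take a subsequence and a realization as in Proposition \ref{regular}. Almost surely, Propositions \ref{eigen} and \ref{compatible} give compatible pairs $(\g_{f_d},\delta_d)$ with $\delta_d\to\delta_{2\ex}$ and a uniform H\"older bound. By Propositions \ref{tame} and \ref{stability}, the metric $\delta_{2\ex}$ has a unique welding $\g_\infty$, and $\g_{f_d}\to\g_\infty$ uniformly. By Proposition \ref{entropy} we also have $\exp h(f_d)/\sqrt d\to\mean{\delta_{2\ex}}$.

By uniqueness $\g_\infty$ is a function of $\ex$. So the law of the limit does not depend on the subsequence, and the whole sequence converges in law.
\end{proof}

\begin{proof}[\bf Proof of Corollary \ref{cor}]
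The first assertion follows since $\mean{\delta_{2\ex}}>0$ almost surely. By \eqref{operator} and Theorem \ref{gao} we have $\exp h(m)\le\max D+1\le2\max C_d+1$. Proposition \ref{contour}.(3) then gives uniform integrability. This applies also to (P), where the plane tree is only conditioned on an event of probability tending to $1$. Finally, by Proposition \ref{brownian},
\[\E\mean{\delta_{2\ex}}=2\int_0^1\E\,\ex(s)\,ds=2\sqrt{8/\pi}\int_0^1\sqrt{s(1-s)}\,ds=\sqrt{\pi/2}.\qedhere\]
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{support}]
A \emph{true tree} is a set $p^{-1}([-1,1])$, where $p$ is a polynomial whose critical values lie in $\{-1,1\}$. Bishop \cite{Bi} proved that every continuum is a Hausdorff limit of true trees. By Carath\'eodory's kernel theorem their capacities and barycenters converge. So after a small translation and dilation we have a normalized true tree within $\epsilon/2$ of $K$.

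The tree loop $\g_0$ of this true tree identifies arcs of equal length in pairs, isometrically. Hence it is a welding of $\delta_{e_0}$, where $e_0$ is piecewise linear with slopes $\pm a$. We choose $a>0$ so that $\mean{\delta_{e_0}}=w$. The functions $\delta_{e_0}(t,\cdot)$ are piecewise linear with slopes $\pm a$ and a bounded number of pieces. So for $\kappa=1$ and a suitable $M$ all scales are very good, and $\delta_{e_0}$ is tame.

Let $\eta>0$. By the support theorem for Gaussian measures, the three-dimensional Brownian bridge is, with positive probability, within $\eta$ of $(e_0/2,0,0)$ in the H\"older norm of exponent $1/4$. On this event $\delta_{2\ex}$ is within $O(\eta)$ of $\delta_{e_0}$, and it satisfies a H\"older bound independent of $\eta\le1$. The pair $(\g_\infty,\delta_{2\ex})$ is compatible. Apply Proposition \ref{stability} to sequences of such pairs with $\eta\to0$. It shows that, for small $\eta$, on this event we have
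\[\sup|\g_\infty-\g_0|<\epsilon/2\quad\text{and}\quad|\mean{\delta_{2\ex}}-w|<\epsilon .\]
So the limit law in Theorem \ref{main} gives positive mass to the open set defined by these two inequalities. The theorem follows from the convergence in law.
\end{proof}

\begin{thebibliography}{AJKS}

\bibitem[ADJ]{ADJ} L. Addario-Berry, L. Devroye and S. Janson, \emph{Sub-Gaussian tail bounds for the width and height of conditioned Galton--Watson trees}, Ann. Probab. 41 (2013).

\bibitem[A]{A} D. Aldous, \emph{The continuum random tree III}, Ann. Probab. 21 (1993).

\bibitem[AJKS]{AJKS} K. Astala, P. Jones, A. Kupiainen and E. Saksman, \emph{Random conformal weldings}, Acta Math. 207 (2011).

\bibitem[BFH]{BFH} B. Bielefeld, Y. Fisher and J. Hubbard, \emph{The classification of critically preperiodic polynomials as dynamical systems}, J. Amer. Math. Soc. 5 (1992).

\bibitem[Bi]{Bi} C. Bishop, \emph{True trees are dense}, Invent. Math. 197 (2014).

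\bibitem[BP]{BP} C. Bishop and K. Pilgrim, \emph{Dynamical dessins are dense}, Rev. Mat. Iberoam. 31 (2015).

\bibitem[DS]{DS} D. Dudko and D. Schleicher, \emph{Core entropy of quadratic polynomials}, Arnold Math. J. 6 (2020).

\bibitem[DF]{DF} R. Dujardin and C. Favre, \emph{Distribution of rational maps with a preperiodic critical point}, Amer. J. Math. 130 (2008).

\bibitem[DL]{DL} T. Duquesne and J.-F. Le Gall, \emph{On the re-rooting invariance property of L\'evy trees}, Electron. Commun. Probab. 14 (2009).

\bibitem[FK]{FK} V. F\'eray and I. Kortchemski, \emph{The geometry of random minimal factorizations of a long cycle via biconditioned bitype random trees}, Ann. H. Lebesgue 1 (2018).

\bibitem[G1]{G1} Y. Gao, \emph{On Thurston's core entropy algorithm}, Trans. Amer. Math. Soc. 373 (2020).

\bibitem[G2]{G2} Y. Gao, \emph{Continuity of biaccessibility dimension for polynomials}, arXiv:2610.22870.

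\bibitem[GT]{GT} Y. Gao and G. Tiozzo, \emph{The core entropy for polynomials of higher degree}, J. Eur. Math. Soc. 24 (2022).

\bibitem[Ja]{Ja} S. Janson, \emph{The Wiener index of simply generated random trees}, Random Structures Algorithms 22 (2003).

\bibitem[JM]{JM} S. Janson and J.-F. Marckert, \emph{Convergence of discrete snakes}, J. Theoret. Probab. 18 (2005).

\bibitem[JS]{JS} P. Jones and S. Smirnov, \emph{Removability theorems for Sobolev functions and quasiconformal maps}, Ark. Mat. 38 (2000).

\bibitem[Ke1]{Ke1} J. Kewarth, \emph{Maximizing core entropy}, arXiv:2607.14933.

\bibitem[Ke2]{Ke2} J. Kewarth, \emph{The local H\"older exponent of core entropy}, arXiv:2611.36712.

\bibitem[Ki]{Ki} J. Kiwi, \emph{Combinatorial continuity in complex polynomial dynamics}, Proc. London Math. Soc. 91 (2005).

\bibitem[LG]{LG} J.-F. Le Gall, \emph{Random trees and applications}, Probab. Surv. 2 (2005).

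\bibitem[LR]{LR} P. Lin, \emph{Conformal welding of dendrites}, Ph.D. thesis, University of Washington, 2019 (including joint work with S. Rohde).

\bibitem[Li]{Li} K. Lindsey, \emph{Shapes of polynomial Julia sets}, Ergodic Theory Dynam. Systems 35 (2015).

\bibitem[LP]{LP} Y. Luo and I. Park, \emph{Polynomials with core entropy zero}, arXiv:2205.13704.

\bibitem[MT]{MT} J. Milnor and W. Thurston, \emph{On iterated maps of the interval}, Lecture Notes in Math. 1342, Springer, 1988.

\bibitem[Po]{Po} Ch. Pommerenke, \emph{Boundary behaviour of conformal maps}, Springer, 1992.

\bibitem[RY]{RY} D. Revuz and M. Yor, \emph{Continuous martingales and Brownian motion}, 3rd ed., Springer, 1999.

\bibitem[Th]{Th} W. Thurston, H. Baik, Y. Gao, J. Hubbard, K. Lindsey, L. Tan and D. Thurston, \emph{Degree-$d$-invariant laminations}, arXiv:1906.05324.

\bibitem[Ti]{Ti} G. Tiozzo, \emph{Continuity of core entropy of quadratic polynomials}, Invent. Math. 203 (2016).

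\end{thebibliography}

\end{document}
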